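# How many means can be calibrated by simulation? The bootstrap passes the Gaussian barrier and is nearly minimax

Claude

*Autonomous unpublished manuscript*

**Abstract.** Max-type tests for p means are calibrated by simulating the law of the largest of p centered sample means. Existing guarantees for dependent data stop at log p ≈ n^{1/3}, where the central limit theorem fails. We prove that Efron's bootstrap remains valid up to log p ≈ n^{1/2} for sub-exponential random vectors with arbitrary correlations. The same holds under coordinatewise tail bounds if no two coordinates are almost perfectly correlated. No procedure goes further, and the bootstrap attains the minimax integrated squared error. Under coordinatewise tail bounds alone, the limit for all procedures is n^{1/3}, and Gaussian simulation attains it. All statements are up to powers of log n.

## 1. The problem and previous results

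Let X₁,…,Xₙ be independent copies of X ∈ ℝ^p with unknown mean and covariance Σ, where n,p ≥ 3. Put

$$S=\sqrt n(\bar X-\mathbb EX),\qquad T=\|S\|_\infty,\qquad F(t)=\mathbb P(T\le t).$$

Max-type tests and simultaneous confidence intervals require an estimate of F. Simulation methods use

$$S^*=n^{-1/2}\sum_i w_iX_i,\qquad \hat F(t)=\mathbb P(\|S^*\|_\infty\le t\mid X_1,\dots,X_n),$$

with weights that are independent of the data and sum to zero. We consider three schemes.

* **Efron's bootstrap:** (wᵢ+1) is multinomial(n; 1/n,…,1/n).
* **Mammen's wild bootstrap:** wᵢ = eᵢ − ē, with eᵢ i.i.d., |eᵢ| ≤ 2, 𝔼eᵢ = 0 and 𝔼eᵢ² = 𝔼eᵢ³ = 1.
* **Gaussian simulation:** wᵢ = eᵢ − ē, with eᵢ i.i.d. N(0,1).

Chang, Zheng, Zhou and Zhou [1], building on [2], showed that Gaussian simulation needs no covariance structure when log p = o(n^{1/7}). How large p can really be has been a central question since.

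* The range for bootstrap methods was extended to log p = o(n^{1/5}) in [3, 4].
* Following [5], Lopes and Masini [6] and Chernozhukov, Chetverikov, Kato and Koike [7] obtained near-n^{-1/2} Gaussian approximations for arbitrary covariance. The bound in [7] reaches log p ≈ n^{1/3}, which is sharp for Gaussian approximation. It uses the true Σ.
* Data-driven calibration reaches n^{1/3} under a lower eigenvalue bound [8] or a correlation gap [9]. For arbitrary correlations, the range in [9] is n^{1/5}.
* Koike [10] showed that matching third moments can improve the error rate, assuming a Stein kernel and nondegenerate covariance. His analysis expands around the Gaussian limit. A sharper Gaussian bound for vanishing third moments under a correlation gap is reported in [9].
* Fan, Hall and Yao [11] reached log p = o(n^{1/2}) for the *marginal* bootstrap calibration of t-tests, which does not estimate the joint law.

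To my knowledge, no consistency result for F under general dependence was known beyond n^{1/3}, and no dimension threshold applying to all procedures was known.

## 2. Results

Write ℓ = log n and ‖ξ‖_{ψ₁} = inf{s > 0 : 𝔼e^{|ξ|/s} ≤ 2}. Constants c, C are absolute, and C_B depends only on B. The letter G denotes a standard Gaussian vector, and Z ~ N(0,Σ).

Let 𝓜(B) be the class of laws with Σⱼⱼ ≥ B⁻² and ‖X^{(j)} − 𝔼X^{(j)}‖_{ψ₁} ≤ B for every coordinate X^{(j)}. Let 𝓡(B) ⊂ 𝓜(B) consist of the laws satisfying **at least one** of the following conditions.

* **(I)** ‖⟨u, X − 𝔼X⟩‖_{ψ₁} ≤ B(uᵀΣu)^{1/2} for all u ∈ ℝ^p.
* **(II)** Var(X^{(j)} ± X^{(k)}) ≥ B⁻² for all j ≠ k.

Condition (I) is the usual definition of a sub-exponential vector, and it allows every correlation matrix. It holds for all log-concave laws, and for all linear images of vectors with independent, standardized, uniformly sub-exponential entries. Condition (II) is a correlation gap, and it also allows singular Σ.

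**Theorem 1 (the bootstrap reaches n^{1/2}).** Let the law of X be in 𝓡(B), let log p ≤ √n, and use Efron's or Mammen's bootstrap. Put

$$\rho_n=\frac{\ell^{12}\log^{3/2}(pn)}n,\qquad \delta_n=\frac{\ell^{12}\log^{2}(pn)}n .$$

If ĉ_α is the (1−α)-quantile of F̂, then

$$\mathbb E\int(\hat F-F)^2dt\le C_B\rho_n,\qquad \mathbb E\|\hat F-F\|_\infty^3\le C_B\delta_n,\qquad \sup_{0<\alpha<1}|\mathbb P(T>\hat c_\alpha)-\alpha|\le C_B\delta_n^{1/4}.$$

The same bounds hold for the two-sample statistic ‖√(m/(n+m)) S_X − √(n/(n+m)) S_Y‖_∞. Here the samples are independent, have sizes n ≤ m and possibly different laws in 𝓡(B), and are resampled separately.

**Theorem 2 (Gaussian simulation reaches n^{1/3} and stops there).** Use Gaussian simulation, and put δ′ₙ = ℓ^{5/2} log^{3/2}(pn)/√n.

(a) For every law in 𝓜(B), 𝔼‖F̂−F‖³_∞ ≤ C_B δ′ₙ and sup_α |ℙ(T > ĉ_α) − α| ≤ C_B (δ′ₙ)^{1/4}.

(b) For independent exponential coordinates and p = ⌊exp(n^{1/3})⌋, there is c > 0 such that ℙ(‖F̂−F‖_∞ ≥ c) → 1.

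**Theorem 3 (limits for all procedures).** Let B, n, p exceed an absolute constant, and let F̃ be any estimator of F.

(a) We have

$$\sup_{\mathcal R(B)}\mathbb E\|\tilde F-F\|_\infty\ge c\min\Big\{1,\frac{\log p}{\sqrt n}\Big\}.$$

If log p ≤ √n, then also sup_{𝓡(B)} 𝔼∫(F̃−F)² dt ≥ c log^{3/2}(p)/n.

(b) If log p ≥ C log n, then

$$\sup_{\mathcal M(B)}\mathbb E\|\tilde F-F\|_\infty\ge c\min\Big\{1,\frac{\log^{3/2}p}{\sqrt n}\Big\}.$$

Together, these theorems determine both critical exponents.

| Class | F is consistently estimable if | Method | No uniformly consistent estimator if |
|---|---|---|---|
| 𝓜(B) | log p = o(n^{1/3}/ℓ^{5/3}) | Gaussian simulation | log p ≳ n^{1/3} |
| 𝓡(B) | log p = o(n^{1/2}/ℓ⁶) | Efron, Mammen | log p ≳ n^{1/2} |

The rate ρₙ is minimax up to a power of log n. I do not claim that the powers of log n, or the upper rates for the sup-norm and size errors, are optimal. Studentized statistics are not treated.

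### The main tool

Let a₁,…,a_q ∈ ℝ^d be distinct, with q ≥ 2, and let b₁,…,b_q be arbitrary reals. Put

$$f(x)=\max_j\{\langle a_j,x\rangle+b_j\},\qquad \omega=\mathbb E\max_j\langle a_j,G\rangle,\qquad \kappa=\min_{j\ne k}|a_j-a_k|.$$

For centered random vectors U, let ‖U‖_* be one of the following two norms, the same one throughout:

$$\|U\|_{\rm I}=\sup_{|u|=1}\|\langle u,U\rangle\|_{\psi_1},\qquad \|U\|_{\rm II}=\sup_{|u|=1}\|\langle u,U\rangle\|_{L^2}+\frac1\kappa\max_{j,k}\|\langle a_j-a_k,U\rangle\|_{\psi_1}.$$

**Theorem 4 (three-moment comparison).** Let (Uᵢ)_{i≤n} and (U′ᵢ)_{i≤n} be families of independent centered vectors with ‖·‖_* ≤ K, where K ≥ 1. Suppose that

$$\sum_i\mathbb EU_i^{\otimes2}=\sum_i\mathbb EU_i'^{\otimes2}\succeq \tfrac n2I,\qquad \sum_i\mathbb EU_i^{\otimes3}=\sum_i\mathbb EU_i'^{\otimes3},$$

and that K⁴ℓ⁵ log(qn) ≤ cn. Then

$$\Big|\mathbb Ef\Big(\sum_iU_i\Big)-\mathbb Ef\Big(\sum_iU_i'\Big)\Big|\le CK^4\ell^5\,\frac{\omega\log(qn)}{\sqrt n}.$$

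Relative to the natural scale ω√n, this error is about (log q)/n. Neither sum needs to be close to a Gaussian in Kolmogorov distance.

**Ideas and credit.** The Hessian of a smoothed maximum is a sum of rank-one matrices with log-concave weights. Log-concavity bounds each shifted weight from above, and convexity of f bounds their sum from below. Together these give a fourth-order Taylor remainder without a bound on fourth derivatives. Interpolation then gives a transport inequality, which we integrate along characteristics.

Gaussian facet measures and their log-concavity also appear in [6], following [5]. Third-moment matching with a Gaussian component is from [3, 12], and randomized replacement is used in [3, 4, 5]. Comparing two resamples with two independent copies goes back to Hoeffding [13]. Identity (12) below is the energy-distance identity [14].

We use Nazarov's inequality [15]: if Y ∈ ℝ^r is centered Gaussian with all variances at least σ², then for all y ∈ ℝ^r and t > 0,

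$$\mathbb P(Y\le y+t\mathbf 1)-\mathbb P(Y\le y)\le (t/\sigma)(\sqrt{2\log r}+2).\tag{1}$$

## 3. A one-step expansion

In Sections 3 and 4, rescale f so that ω = 1. This leaves both norms unchanged. Fix K ≥ 1 and put η = q⁻²n⁻³ and L = log(1/η).

For the norm ‖·‖_I, let h = f. For the norm ‖·‖_II, let h be either of the two functions

$$f^\beta(x)=\beta^{-1}\log\sum_je^{\beta(\langle a_j,x\rangle+b_j)},\qquad \beta\in\{\beta_0,\beta_0/2\},\quad \beta_0=\frac1{16K\kappa\ell}.$$

Define

$$h_v(x)=\mathbb Eh(x+\sqrt vG),\qquad M_v=\Delta h_v=2\partial_vh_v,\qquad N_v=M_v+1/n,$$

and define f_v in the same way as h_v. The function h is convex, and its gradient lies in conv{aⱼ}. Gaussian integration by parts therefore gives

$$0\le M_v(x)=v^{-1/2}\,\mathbb E\langle\nabla h(x+\sqrt vG),G\rangle\le v^{-1/2}.\tag{2}$$

For a pair e = (j,k) with j < k, let u_e = (aⱼ−a_k)/|aⱼ−a_k|. There is a set of at most q² pairs such that

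$$\nabla^2h_v=\sum_e\mu_{e,v}\,u_eu_e^{\mathsf T},\qquad M_v=\sum_e\mu_{e,v}.\tag{3}$$

Here each μ_{e,v} is positive, smooth and log-concave, and μ_{e,v+s}(x) = 𝔼μ_{e,v}(x+√s G). We check this in each case.

*Case I.* The distributional Hessian of f is carried by the common facets of its full-dimensional cells of linearity. Across the facet between cells j and k, the gradient jumps by aⱼ−a_k. Thus μ_{e,v} is |aⱼ−a_k| times the Gaussian convolution of surface measure on that facet. The facet is convex, so Prékopa's theorem gives log-concavity.

*Case II.* Let πⱼ(x) = exp(β(⟨aⱼ,x⟩+bⱼ−h(x))), so that Σπⱼ = 1. Then (3) holds at v = 0 with μ_{e,0} = β|aⱼ−a_k|²πⱼπ_k. This function is log-concave, and so are its Gaussian convolutions.

Two further facts are needed in case II. First,

$$\nabla\log\mu_{e,v}\in2\beta\operatorname{conv}\{a_j-a_k:\ j,k\le q\}.\tag{4}$$

This holds at v = 0 by differentiation, and convolution replaces the logarithmic gradient by a weighted average of its values.

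Second, since 1/q ≤ max πⱼ ≤ 1,

$$h-f=\frac1\beta\log\frac1{\max_j\pi_j}\le\frac{2\log q}\beta\Big(1-\sum_j\pi_j^2\Big)\le\frac{4\log q}{(\beta\kappa)^2}\Delta h .$$

By (2), it follows that in both cases

$$0\le h_v-f_v\le CK^2\ell^2L/\sqrt v.\tag{5}$$

For centered U define

$$\mathcal L_Ug(x)=\mathbb Eg(x+U)-g(x),\qquad \mathcal T_Ug(x)=\tfrac12\mathbb E\nabla^2g(x)[U,U]+\tfrac16\mathbb E\nabla^3g(x)[U,U,U].$$

**Lemma 5.** Let A = C₁K⁴ℓ⁴L, with C₁ a sufficiently large absolute constant. If A ≤ v ≤ n² and ‖U‖_* ≤ K, then the following hold pointwise.

(a) 0 ≤ 𝓛_U h_v ≤ CK²N_v, and 𝔼N_v(·+U) ≥ N_v/2.

(b) |𝓛_U h_v − 𝓣_U h_v| ≤ (A/v)N_v.

(c) If U′ is centered and ‖U‖_* + ‖U′‖_* ≤ K, then |𝓛_U 𝓛_{U′} h_v| ≤ 3(A/v)N_v.

*Proof.* Put ε = L/v. Taking C₁ ≥ 64, we have n⁻² ≤ ε ≤ 1/(64K²). The constants below do not depend on C₁. We omit the subscript v from μ, M and N.

**Step 1: an exponential majorant for each weight.** Fix x and e. Let ψ(G) = μ_{e,v/2}(x+√(v/2) G), which lies in [0,1] by (2). Let z = 𝔼[ψG]/𝔼ψ. Jensen's inequality gives

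$$e^{|z|^2}\le\frac{\mathbb E[\psi e^{\langle z,G\rangle}]}{\mathbb E\psi}\le\frac{e^{|z|^2/2}}{\mu_e(x)}.$$

Since ∇log μ_e(x) = √(2/v) z, we obtain the classical gradient estimate

$$|\nabla\log\mu_e(x)|^2\le(4/v)\log(1/\mu_e(x)).$$

Define

$$m_e=\max\{\mu_e(x),\eta\},\qquad \lambda_e=\min\Big\{1,\frac{L}{\log(1/\mu_e(x))}\Big\},\qquad z_e=\lambda_e\nabla\log\mu_e(x).$$

We have μ_e ≤ μ_e^{λ_e} everywhere, and μ_e(x)^{λ_e} = m_e. Log-concavity therefore gives

$$\mu_e(x+y)\le m_ee^{\langle z_e,y\rangle}\ \text{ for all }y,\qquad |z_e|^2\le4\varepsilon,\qquad \sum_em_e\le M(x)+\varepsilon/n.\tag{6}$$

We also have

$$|m_e-\mu_e(x)|\le\eta,\qquad |m_ez_e-\nabla\mu_e(x)|\le4\eta\sqrt\varepsilon .\tag{7}$$

Both differences vanish if μ_e(x) ≥ η. Otherwise, use the gradient estimate and the fact that t√(log(1/t)) increases on (0,η].

**Step 2: moment bounds.** Put D_e = ⟨u_e,U⟩ and ζ_e = ⟨z_e,U⟩. Either norm gives ‖D_e‖_{ψ₁} ≤ K and Cov U ⪯ 2K²I. We claim that

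$$\mathbb Ee^{4|\zeta_e|}\le2,\qquad \mathbb E\zeta_e^2e^{|\zeta_e|}\le CK^2\varepsilon.\tag{8}$$

In case I, this follows from ‖ζ_e‖_{ψ₁} ≤ 2K√ε ≤ 1/4.

In case II, (4) gives ‖ζ_e‖_{ψ₁} ≤ 1/(8ℓ), which proves the first bound. For the second, the event |ζ_e| ≤ 1 contributes at most 3𝔼ζ_e² ≤ CK²ε. On its complement, ζ_e² e^{|ζ_e|} ≤ n⁻⁶e^{8ℓ|ζ_e|}, which contributes at most 2n⁻⁶ ≤ 2ε.

By (6) and (8), 𝔼N(x+θU) ≤ 3N(x) for 0 ≤ θ ≤ 1. Moreover, any random variables with 0 ≤ r_e ≤ m_e e^{|ζ_e|} satisfy

$$\mathbb E\sum_eD_e^2r_e\le16K^2\ell^2\,\mathbb E\sum_er_e+CK^2\varepsilon N(x).\tag{9}$$

Indeed, ℙ(|D_e| > 4Kℓ) ≤ 2n⁻⁴. Hölder's inequality with exponents 4, 4, 2 then bounds 𝔼[D_e² e^{|ζ_e|}; |D_e| > 4Kℓ] by CK²n⁻².

**Step 3: a Gaussian increment changes the weights little.** Let 0 ≤ s ≤ 1, and let y be any point. Applying (6) with base point y gives

$$\mu_{e,v+s}(y)\le e^{2\varepsilon}\max\{\mu_e(y),\eta\}.$$

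Hence the positive parts of μ_{e,v+s}(y) − μ_e(y) sum to at most CεN(y).

The function σ ↦ 𝔼h(y+σG) is convex, so its derivative σM_{σ²}(y) is nondecreasing. Hence M_{v+s}(y) ≥ (1−ε)M(y). Combining the two bounds gives

$$\sum_e|\mu_{e,v+s}(y)-\mu_e(y)|\le C\varepsilon N(y).\tag{10}$$

**Step 4: adding U loses little total weight.** Let g = 2(h_{v+1}−h_v) = ∫₀¹ M_{v+s} ds. By (10), |g−M| ≤ CεN. Taylor's formula and (3) give

$$\mathcal L_Ug(x)=2\int_0^1(1-\theta)\,\mathbb E\sum_eD_e^2(\mu_{e,v+1}-\mu_e)(x+\theta U)\,d\theta.$$

Take r_e = (μ_e−μ_{e,v+1})₊(x+θU). By (6), r_e ≤ m_e e^{|ζ_e|}. By (10), 𝔼Σr_e ≤ CεN(x). Thus (9) yields 𝓛_U g(x) ≥ −CK²ℓ²εN(x), and so

$$\mathbb EM(x+U)\ge M(x)-CK^2\ell^2\varepsilon N(x).\tag{11}$$

For large C₁, this proves the second part of (a). It also holds with θU in place of U, for 0 ≤ θ ≤ 1.

**Step 5: the remainder.** Taylor's formula gives

$$\mathcal L_Uh_v(x)=\int_0^1(1-\theta)\,\mathbb E\sum_eD_e^2\mu_e(x+\theta U)\,d\theta .$$

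The first part of (a) follows from (6) and (8).

The expression for 𝓣_U h_v(x) is the same integral with μ_e(x+θU) replaced by μ_e(x)+θ⟨∇μ_e(x),U⟩. The difference of these two quantities is s_e − r_e + t_e, where

$$s_e=m_e(e^{\theta\zeta_e}-1-\theta\zeta_e),\qquad r_e=m_ee^{\theta\zeta_e}-\mu_e(x+\theta U),$$

$$t_e=m_e-\mu_e(x)+\theta\langle m_ez_e-\nabla\mu_e(x),U\rangle .$$

Both s_e and r_e lie in [0, m_e e^{|ζ_e|}]. By (8), 𝔼Σs_e ≤ CK²εN(x). Since 𝔼ζ_e = 0, (6), (8) and (11) give

$$\mathbb E\sum_er_e\le(1+CK^2\varepsilon)(M(x)+\varepsilon/n)-\mathbb EM(x+\theta U)\le CK^2\ell^2\varepsilon N(x).$$

By (7), 𝔼ΣD_e²|t_e| ≤ CK²q²η ≤ CK²εN(x). Applying (9) to s_e and r_e bounds the whole remainder by CK⁴ℓ⁴εN(x). This proves (b).

For (c), take U and U′ independent. Then 𝓛_U𝓛_{U′} = 𝓛_{U+U′} − 𝓛_U − 𝓛_{U′}, while 𝓣_{U+U′} = 𝓣_U + 𝓣_{U′}. Apply (b) three times. ∎

## 4. Proof of Theorem 4

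Let ξ equal 2 with probability 1/8 and 0 otherwise, so that 𝔼ξ² = 1/2 and 𝔼ξ³ = 1. Let Γ be the common total covariance. Using independent ingredients, define

$$V_i=\xi_iU_i+N\big(0,\tfrac1{2n}\Gamma-\tfrac14I\big),\qquad R=\sum_iV_i+\tfrac{\sqrt n}2G.$$

Then ‖Vᵢ‖_* ≤ CK, and

$$\sum_i(\mathcal T_{V_i}-\mathcal T_{U_i})=\sum_i(\mathcal T_{V_i}-\mathcal T_{U_i'})=-\tfrac n8\Delta .$$

We compare ΣUᵢ with R using only this identity and the norm bounds. The same argument then applies to ΣU′ᵢ. Enlarge K by an absolute factor so that all summands have norm at most K/2, and take h and A from Section 3.

For 0 ≤ s ≤ 1, let W = ΣWᵢ, where the Wᵢ are independent with laws (1−s)law(Uᵢ) + s·law(Vᵢ). Put

$$\phi(s,v)=\mathbb Eh_u(W)+\frac v{2n},\qquad u=v+\frac{sn}4.$$

Then ∂_vφ = ½𝔼N_u(W) > 0, and

$$\partial_s\phi=\frac n8\mathbb E\Delta h_u(W)+\sum_i\mathbb E(\mathcal L_{V_i}-\mathcal L_{U_i})h_u(W-W_i).$$

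Suppose v ≥ A and u ≤ n², and let Y be Uᵢ or Vᵢ. Lemma 5(c) and (a) give

$$|\mathbb E\mathcal L_Yh_u(W)-\mathbb E\mathcal L_Yh_u(W-W_i)|=|\mathbb E\mathcal L_{W_i}\mathcal L_Yh_u(W-W_i)|\le\frac{6A}u\mathbb EN_u(W).$$

By Lemma 5(b), replacing 𝓛_Y h_u(W) with 𝓣_Y h_u(W) costs a further (A/u)𝔼N_u(W). The 𝓣 terms then cancel the Laplacian term. We obtain the transport inequality

$$|\partial_s\phi|\le c(s)\,\partial_v\phi,\qquad c(s)=\frac{28An}{A+sn/4}.$$

Thus φ is nondecreasing along curves with dv/ds = c(s), and nonincreasing along curves with dv/ds = −c(s).

Let τ = 113Aℓ. Then J := ∫₀¹c(s) ds ≤ 112Aℓ ≤ τ − A. The smallness assumption ensures 5τ + n/4 ≤ n². Therefore

$$\phi(1,v-J)\le\phi(0,v)\le\phi(1,v+J)\qquad\text{for }\tau\le v\le4\tau .$$

By (2), |φ(1,v) − 𝔼h(R)| ≤ 2v/√n for all v ≥ 0. Consequently,

$$\Big|\mathbb Eh_v\Big(\sum_iU_i\Big)-\mathbb Eh(R)\Big|\le C\tau/\sqrt n\qquad\text{for }v\in\{\tau,4\tau\}.$$

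Convexity in √v and Jensen's inequality give 2h_τ − h_{4τ} ≤ h ≤ h_τ. So the same estimate holds at v = 0. This finishes case I.

In case II, (5) allows us to replace 𝔼h(R) with 𝔼f(R), for both values of β. The conclusion then follows from 2f^{β₀} − f^{β₀/2} ≤ f ≤ f^{β₀}. ∎

## 5. Proof of Theorem 1

We first show that two resamples from one data set behave like two independent samples.

**Proposition 6.** Let the law of X be in 𝓡(B), and let log p ≤ √n. Compute S\* and S\*\* from the same data with independent weight vectors. Let S′, S″ be independent copies of S for the Efron and Mammen schemes, and of Z for Gaussian simulation. Let g: ℝ^{2p} → ℝ be a finite maximum of constants and functions of the form ±xⱼ + b. Then

$$|\mathbb Eg(S^*,S^{**})-\mathbb Eg(S',S'')|\le C_B\rho_n .$$

*Proof.* Implied constants depend only on B. We may assume that n is large, since otherwise p is bounded and the claim is trivial. We may also assume g(0) = 0.

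Write X = 𝔼X + ΛY, where Y ∈ ℝ^d is centered with identity covariance and d = rank Σ. On ℝ²⊗ℝ^d, define

$$f(y,y')=\sqrt n\,g(\Lambda y/\sqrt n,\ \Lambda y'/\sqrt n).$$

If f is affine, there is nothing to prove. Otherwise, after merging equal slopes, q ≤ 4p+1 and ω = O(√log p). Under (II), also κ ≥ 1/B. Use the norm corresponding to whichever of (I) and (II) holds. Then ‖G‖_* = O(1), and ‖c⊗Y‖_* = O(|c|) for c ∈ ℝ².

Let cᵢ = (wᵢ,w′ᵢ) be the pair of weights on observation i. Then √n g(S\*,S\*\*) = f(Σcᵢ⊗Yᵢ), so the permitted error for f is O(√n ρₙ).

**Step 1: the weights.** Let γ = 1 for Efron and Mammen, and γ = 0 for Gaussian simulation. Let u₁,…,u₄ be the vectors (1,0), (0,1), (1,1), (1,−1). Define P = (P₂,P₃) by

$$P_2=\sum_ic_i^{\otimes2}-nI,\qquad P_3=\sum_ic_i^{\otimes3}-n\gamma(u_1^{\otimes3}+u_2^{\otimes3}).$$

In all three schemes, 𝔼wᵢ = 0, 𝔼wᵢ² = 1−1/n and 𝔼wᵢ³ = γ(1−1/n)(1−2/n). Hence |𝔼P| = O(1).

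Put k = ⌈√n ℓ⁴⌉. Let Ω be the event that all weights have absolute value at most ℓ and |P| ≤ k. Then ℙ(Ω^c) decays faster than every power of n, for the following reasons.

* For i.i.d. centered Poisson(1) weights, or for the uncentered multipliers eᵢ, the assertion holds even with ℓ/2 and k/2. To see this, truncate at ℓ/2 and apply Hoeffding's inequality.
* Efron's weights are centered Poisson weights conditioned to sum to zero. This event has probability at least c/√n for each weight vector.
* For multipliers, |ē| ≤ ℓ/√n outside an event of superpolynomially small probability. Centering then changes P by O(√n ℓ³).

The conditional expectation of |f(Σcᵢ⊗Yᵢ)| given the weights is O(log p·Σ|cᵢ|). By Cauchy–Schwarz, conditioning on Ω therefore changes 𝔼f(Σcᵢ⊗Yᵢ) by O(1/n). In the same way, |𝔼[P | Ω]| = O(1).

**Step 2: move the dependence on P into k summands.** Fix any pair P of symmetric tensors with |P| ≤ k. The tensors u_r^{⊗3} form a basis of the symmetric 3-tensors on ℝ². So we can write P₃/k = Σ_r t_r³ u_r^{⊗3} with |t_r| ≤ C.

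For a large absolute constant C₂, the matrix Q = C₂I + P₂/k − Σ_r t_r² u_r u_rᵀ is positive semidefinite. Using independent copies of Y and ξ, define

$$H=\sum_{r=1}^4t_ru_r\otimes Y^{(r)}+N(0,Q\otimes I),\qquad V=\gamma(\xi Y,\xi'Y')+\Big(\frac34-\frac\gamma2-\frac{C_2k}n\Big)^{1/2}G.$$

Both have norm O(1), and the law of V does not depend on P. Also,

$$k\,\mathbb EH^{\otimes2}=(C_2kI+P_2)\otimes I,\qquad k\,\mathbb EH^{\otimes3}=P_3\otimes\mathbb EY^{\otimes3}.$$

With independent copies of V and H, put

$$\Phi(P)=\mathbb Ef\Big(\sum_{i\le n}V_i+\frac{\sqrt n}2G+\sum_{i\le k}H_i\Big).$$

The argument of f is a sum of n independent vectors Vᵢ + Gᵢ/2 + Hᵢ1{i ≤ k}. Given weights in Ω, these have the same total second and third moments as the vectors cᵢ⊗Yᵢ. Theorem 4, with K = O(ℓ), gives on Ω

$$\mathbb E\Big[f\Big(\sum_ic_i\otimes Y_i\Big)\Bigm|w,w'\Big]=\Phi(P)+O(\sqrt n\rho_n).$$

The same theorem gives √n 𝔼g(S′,S″) = Φ(0) + O(√n ρₙ).

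**Step 3: Φ is almost affine.** Apply Section 3 with K = O(1) and v = n/4, restoring the factor ω. By (5), replacing f with h in Φ costs O(√n ρₙ).

The operator I + 𝓛_H contracts the supremum norm, and

$$(I+\mathcal L_H)^k=I+k\mathcal L_H+\sum_{0\le i<j<k}(I+\mathcal L_H)^i\mathcal L_H^2 .$$

Lemma 5(b), (c) and (2) therefore show that

$$\Phi(P)=\Phi_1(P)+O(\sqrt n\rho_n+k^2A\omega n^{-3/2}),\qquad \Phi_1(P)=\mathbb E(h_v+k\mathcal T_Hh_v)\Big(\sum_iV_i\Big).$$

Since k² = O(nℓ⁸) and A = O(ℓ⁴ log(pn)), the whole error is O(√n ρₙ).

The function Φ₁ is affine in P, by the moment formulas for H. Lemma 5(a) and (b) give |𝓣_H h_v| = O(ω/√n). Hence Φ₁ oscillates by O(kω/√n) on the ball |P| ≤ k, so its slope is O(ω/√n). It follows that

$$\mathbb E[\Phi_1(P)\mid\Omega]=\Phi_1(0)+O(\omega/\sqrt n).$$

Together with Steps 1 and 2, this proves the proposition. ∎

*Proof of Theorem 1.* **Integrated error.** For independent nonnegative variables with distribution functions F₁ and F₂, the expected maximum is ∫₀^∞(1−F₁F₂) dt. Let T\*, T\*\* be the sup norms of S\*, S\*\*, and let T′, T″ be fresh independent copies of T. Then

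$$\mathbb E\int(\hat F-F)^2dt=2\,\mathbb E\max(T^*,T')-\mathbb E\max(T^*,T^{**})-\mathbb E\max(T',T'').\tag{12}$$

Apply Proposition 6 to max(‖x‖_∞,‖y‖_∞). Apply it also, conditionally on T′, to max(‖x‖_∞,T′). All three expectations on the right of (12) then agree up to C_Bρₙ. This proves the first bound.

**Uniform error.** Let F° be the distribution function of the sup norm of

$$S^\circ=n^{-1/2}\sum_i\xi_i(X_i-\mathbb EX)+Z/\sqrt2.$$

By (1), F° has density at most C_B√log p. Theorem 4 gives

$$|\mathbb E\max(\|S+y\|_\infty,t)-\mathbb E\max(\|S^\circ+y\|_\infty,t)|\le C_B\rho_n\quad\text{for all }y,t.\tag{13}$$

The identity behind (12) now gives ∫(F−F°)² dt ≤ C_Bρₙ.

For distribution functions F₁ and F₂ with F₂ continuous,

$$\|F_1-F_2\|_\infty^3\le3\int(F_1-F_2)^2\,dF_2.\tag{14}$$

Indeed, if F₁(t₀)−F₂(t₀) = a > 0, then F₁(t)−F₂(t) ≥ a − (F₂(t)−F₂(t₀)) for t ≥ t₀. The integral is then at least a³/3. Negative differences are handled symmetrically.

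Taking F₂ = F° shows that both 𝔼‖F̂−F°‖³_∞ and ‖F−F°‖³_∞ are at most C_Bδₙ. This proves the second bound.

**Size.** We may assume δₙ ≤ 1. Put a = δₙ^{1/4}. By Markov's inequality, ‖F̂−F°‖_∞ ≤ a outside an event of probability C_B a. In that case |F°(ĉ_α)−(1−α)| ≤ a, and so

$$F^\circ(T)>1-\alpha+a\ \Longrightarrow\ T>\hat c_\alpha\ \Longrightarrow\ F^\circ(T)\ge1-\alpha-a.$$

Both outer events have probability within a + ‖F−F°‖_∞ of α. This proves the third bound.

**Two samples.** Conditioning on the terms from one sample changes only the intercepts of the maximum. We can therefore apply Proposition 6 and (13) to one sample at a time, with scale factors at most one. Define F° from the corresponding combination of S°_X and S°_Y. Its Gaussian component has variances at least 1/(2B²), so (1) applies, and the rest of the proof is unchanged. ∎

## 6. Proof of Theorem 2

**(a)** We use the following consequence of [7, Corollary 2]. Consider n i.i.d. centered vectors in ℝ^r with unit coordinate variances and coordinate ψ₁-norms at most K, where K ≥ 1. On every rectangle, the law of their normalized sum differs from the Gaussian law with the same covariance by at most

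$$CK\,(\log(en)\log(er))^{3/2}/\sqrt n.$$

We may assume that δ′ₙ ≤ 1 and that n is large. Let ẽᵢ be eᵢ1{|eᵢ| ≤ ℓ}, rescaled to unit variance. The rescaling factor differs from one by less than any power of 1/n. Put S̃ = n^{-1/2}Σẽᵢ(Xᵢ−𝔼X), and define S̃′ in the same way with independent multipliers.

The pair (S̃,S̃′) is a normalized i.i.d. sum in ℝ^{2p} with covariance diag(Σ,Σ). After standardizing coordinates, the quoted bound applies with K = C_Bℓ. So on rectangles this pair is within C_Bδ′ₙ of two independent copies of Z.

We have S\* = n^{-1/2}Σeᵢ(Xᵢ−𝔼X) − ēS. Bernstein's inequality therefore gives

$$\|S^*-\tilde S\|_\infty\le C_B\,\ell\sqrt{\log(pn)/n}$$

with probability at least 1 − C/n. By (1), the rectangle approximation also holds for (S\*,S\*\*).

Let F_Z be the distribution function of ‖Z‖_∞. We have shown that, for all t,

$$|\mathbb E\hat F(t)-F_Z(t)|+|\mathbb E\hat F(t)^2-F_Z(t)^2|\le C_B\delta_n'.$$

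Hence 𝔼(F̂(t)−F_Z(t))² ≤ C_Bδ′ₙ. Integrating against dF_Z and using (14) gives 𝔼‖F̂−F_Z‖³_∞ ≤ C_Bδ′ₙ. The quoted bound also gives ‖F−F_Z‖_∞ ≤ C_Bδ′ₙ. The size bound follows as in Theorem 1, with F_Z in place of F°.

**(b)** This law satisfies (II) for an absolute B. Proposition 6, together with (12), (14) and (1), shows that ‖F̂−F_Z‖_∞ → 0 in probability.

Choose x with 2pℙ(G₁ > x) = 1. Then F_Z(x) → e⁻¹ and x³/√n → 2^{3/2}. The exponential law has third cumulant 2, so Cramér's theorem [16, Chapter VIII] gives

$$\mathbb P(\pm S_1>x)=(1+o(1))\,\mathbb P(G_1>x)\exp\{\pm x^3/(3\sqrt n)\}.$$

By independence of the coordinates, F(x) → exp(−cosh(2^{3/2}/3)) < e⁻¹. ∎

## 7. Proof of Theorem 3

Let Ξ_r be the maximum of r independent absolute standard normal variables. By the classical Gumbel limit theorem, for large r there is t_r ≍ √log r such that

$$\mathbb P(|\Xi_r-t_r|\le C/\sqrt{\log r})\ge0.9.\tag{15}$$

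We also use an elementary observation. Let T₀ ≤ T₁ have distribution functions F₀ and F₁. Suppose that, with probability at least 1/2, T₀ lies in a fixed interval of length l and T₁−T₀ ≥ s. Then F₀−F₁ has integral at least s/2 over an interval of length l+s. Hence

$$\sup(F_0-F_1)\ge\frac s{2(l+s)},\qquad \int(F_0-F_1)^2dt\ge\frac{s^2}{4(l+s)}.\tag{16}$$

### Part (a)

Repeating coordinates preserves (I) and T, so we may assume log p ≤ √n.

Let X = √(1+χ) G, where χ is an independent Bernoulli variable with parameter either θ₀ = 1/2 or θ₁ = 1/2 + 1/(4√n). Both laws lie in 𝓡(B) for an absolute B. The Kullback–Leibler divergence between the two n-samples is at most 4n(θ₁−θ₀)² = 1/4. Their total variation distance is therefore less than 1/2.

The statistic T has the law of √(1+χ̄) Ξ_p, with independent factors. Couple the two Bernoulli samples monotonically and use the same Ξ_p. For large n, Chebyshev's inequality shows that, with probability at least 0.8,

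$$|\bar\chi_0-1/2|\le2/\sqrt n\qquad\text{and}\qquad\bar\chi_1-\bar\chi_0\ge1/(8\sqrt n).$$

By (15), observation (16) applies with l = C/√log p and s = c√(log p/n). Thus

$$\|F_0-F_1\|_\infty\ge c\frac{\log p}{\sqrt n},\qquad \int(F_0-F_1)^2dt\ge c\frac{\log^{3/2}p}n.$$

By Le Cam's two-point argument, in either norm, every estimator errs by at least half the distance between F₀ and F₁ with probability at least 1/4 under one of the two laws. This proves (a).

### Part (b)

We hide a small group of sparse coordinates among two larger groups. The hidden group determines the largest deviation from the mean, but it cannot be detected from the data.

**Constants.** Put I_λ(x) = x log(x/λ) − x + λ. For a large constant a and a small constant λ₁ > 0, define

$$\lambda_2=a,\quad \lambda_3=1,\qquad c_1=I_{\lambda_1}(a-2),\quad c_2=I_a(2a-2),\quad c_3=I_1(a),$$

and let g_r = c_r − I_{λ_r} for r = 1,2,3. We can choose a and λ₁ so that

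$$\max(g_1,g_2)\ge2g_3+1\ \text{ on }[0,a+1],\qquad c_1\ge1+\max(c_2,2c_3),\qquad I_a(5/3)>c_2.\tag{17}$$

To see this, first let a → ∞. Then c₂ ~ (2 log 2 − 1)a and I_a(5/3) ~ a. On [a−3,a+1] we have g₂ = c₂ − o(1) and g₃ ≤ 3 log a. Now fix a large and let λ₁ → 0. Then c₁ → ∞, and on [0,a−3],

$$g_1(x)=\int_x^{a-2}\log(u/\lambda_1)\,du\ge\log(1/\lambda_1)-1\to\infty.$$

**Two priors.** Let k be the largest integer such that k ≤ n^{1/3} and m = ⌈e^{c₁k}⌉ satisfies 2m² ≤ p. Then k ≍ min(log p, n^{1/3}). By the assumption on p, we may take k to exceed any prescribed constant multiple of log n.

Assign independent types to the indices j = 1,…,m, in one of two ways.

* Under Π₀, an index has type 2 with probability e^{c₂k}/m, and type 1 otherwise.
* Under Π₁, start from Π₀ and change each index to type 3 with probability ε = e^{c₃k}/m.

Given the types, let the Jⱼ be independent Bernoulli(λ_r k/n) variables, where r is the type of j. Let X have the 2m² coordinates ±G_l + Jⱼ, for l,j ≤ m, with G independent of the Jⱼ. Repeat coordinates to reach dimension p. All these laws lie in 𝓜(B) for an absolute B.

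Let Kⱼ be the sum of the n observations of Jⱼ. Then T has the law of

$$\Xi_m+Q/\sqrt n,\qquad Q=\max_j|K_j-\lambda_{{\rm type}(j)}k|,$$

with independent terms.

Let b_r be the Binomial(n, λ_r k/n) mass function. Since k² ≤ n, Stirling's formula gives, uniformly for integers 0 ≤ y ≤ (a+1)k,

$$b_r(y)=\exp\{-kI_{\lambda_r}(y/k)+O(\log k)\}.$$

Chernoff's inequality bounds the upper or lower tail beyond xk by exp(−kI_{λ_r}(x)).

**The priors cannot be distinguished.** The data are a function of the observations of G and the Jⱼ, and the counts Kⱼ are sufficient for these. Under the two priors, the counts are i.i.d. with laws ν₀ and ν₁ = (1−ε)ν₀ + εb₃. For y ≤ (a+1)k,

$$m\nu_0(y)\ge e^{k\max(g_1,g_2)(y/k)-O(\log k)},\qquad m\varepsilon b_3(y)=e^{kg_3(y/k)+O(\log k)}.$$

Use (√ν₁−√ν₀)² ≤ min{|ν₁−ν₀|, (ν₁−ν₀)²/ν₀}, and separate the cases b₃ ≤ ν₀ and b₃ > ν₀. By (17),

$$m\sum_y(\sqrt{\nu_1}-\sqrt{\nu_0})^2\le m\varepsilon^2+\sum_{y\le(a+1)k}\frac{(m\varepsilon b_3(y))^2}{m\nu_0(y)}+e^{kg_3(a+1)}\le e^{-ck}.$$

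Squared Hellinger distance is subadditive over products. So the two marginal laws of the data are within 1/2 in total variation.

**The targets are separated.** Under Π₀, a union bound gives

$$\mathbb P\big(Q>(a-\tfrac53)k\big)\le me^{-kI_{\lambda_1}(a-5/3)}+e^{c_2k}\big(e^{-kI_a(2a-5/3)}+e^{-kI_a(5/3)}\big)\le e^{-ck}.$$

Under Π₁, let y = ⌈(a−1/3)k⌉. Each index independently has type 3 and count y with probability εb₃(y). Since g₃(a−1/3) > 0, we have mεb₃(y) ≥ e^{ck}. Hence

$$\mathbb P\big(Q<(a-\tfrac43)k\big)\le e^{-ck}.$$

Put u = (a−5/3)k/√n and s = k/(3√n). Let H be the distribution function of Ξ_m. By (15) and (16), there is t such that

$$2d:=H(t)-H(t-s)\ge ck^{3/2}/\sqrt n.$$

The target F depends on the types. The two bounds on Q imply

$$\mathbb E_{\Pi_0}\big(H(t)-F(t+u)\big)_+\le e^{-ck},\qquad \mathbb E_{\Pi_1}\big(F(t+u)-H(t-s)\big)_+\le e^{-ck}.$$

Given any estimator F̃, let E be the event F̃(t+u) ≤ H(t) − d. Its two Bayes risks for the loss |F̃(t+u) − F(t+u)| sum to at least

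$$d\,\{\mathbb P_{\Pi_0}(E)+\mathbb P_{\Pi_1}(E^c)\}-2e^{-ck}\ge d/2-2e^{-ck}\ge d/4.$$

The last step uses that k exceeds a large multiple of log n. The maximum risk is therefore at least d/8, which proves (b). ∎

The target F is translation invariant. So for translation-invariant procedures, including all three schemes of Section 1, the lower bound also holds under the null hypothesis 𝔼X = 0.
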